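\documentclass{article}
\usepackage[letterpaper,top=2cm,bottom=2cm,left=3cm,right=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ua}{\underline{a}}
\newcommand{\ub}{\underline{b}}
\newcommand{\uc}{\underline{c}}
\newcommand{\ud}{\underline{d}}
\newcommand{\ue}{\underline{e}}
\newcommand{\up}{\underline{p}}
\newcommand{\ux}{\underline{x}}
\newcommand{\uz}{\underline{z}}
\newcommand{\Span}[1]{\langle #1\rangle}
\newcommand{\alg}{{\operatorname{alg}}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Image}{\operatorname{Im}}
\newcommand{\strong}{\mathrel{\triangleleft}}

\newtheorem{theoremi}{Theorem}
\newtheorem{theorem}{Theorem}[section]
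\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{question}[theorem]{Question}
\newtheorem{subclaim}{Claim}[theorem]

\title{Model theory of free exponential fields: Decidability and stability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent The complex exponential field is undecidable, and the decidability of the real exponential field, which is Tarski's problem, is known only conditionally. We answer the question of whether any field with a non-trivial exponential map is decidable. We give explicit axioms for the free algebraically closed exponential fields and prove, with no unproved hypothesis, that the resulting theory is complete, decidable and stable. In particular, $\CC$ carries an injective exponential map with a decidable and stable theory. For all but countably many $\tau\in\CC$, the smallest algebraically closed subfield of $\CC$ closed under $x\mapsto e^{\tau x}$ is a model. Schanuel's conjecture implies the same for $\tau=1$. We also show that the existence of a decidable exponential map on $\RR$ is equivalent to a positive answer to Tarski's problem.
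\end{abstract}

\tableofcontents

\section{Introduction}

This paper deals with exponential fields, that is, fields $K$ of characteristic $0$ with a non-trivial homomorphism $E\colon(K,+)\to(K^\times,\cdot)$. Tarski \cite{Tar51} asked whether the real exponential field is decidable. His problem is open, and it leads to a more basic one: \emph{is there any exponential field with a decidable theory?} Our goal is to show that there is, and that the free objects among algebraically closed exponential fields are examples.

We first recall what is known. Macintyre and Wilkie \cite{MW96} proved that $\RR_{\exp}$ is decidable if Schanuel's conjecture holds. The recent axiomatization by Berarducci and Gallinaro \cite{BG26} depends on the same conjecture, and Mariaule's decidability theorem for the $p$-adic exponential ring \cite{Mar14} depends on a $p$-adic version. The ring $\ZZ$ is definable in $\CC_{\exp}$, in Zilber's pseudo-exponential fields \cite{Zil05}, and in all existentially closed exponential fields \cite{HK21}, so these are undecidable and unstable. Unconditional results have been obtained for other transcendental functions, namely generic power functions by Jones and Servi \cite{JS11} and generic quasianalytic functions by Miller \cite{Mil10}. To our knowledge, no exponential field was known unconditionally to be decidable, and none was known to be stable.

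Consider the following condition on an exponential field $K$:
\begin{itemize}
\item[$(F)$] Every finite-dimensional $\QQ$-subspace $X\neq 0$ of $K$ has a basis $x_1,\dots,x_n$ such that $E(x_n)$ is transcendental over $\QQ(x_1,\dots,x_n,E(x_1),\dots,E(x_{n-1}))$.
\end{itemize}

\begin{theoremi}[Lemma \ref{lem_axioms}, Theorems \ref{thm_complete} and \ref{thm_stable}, Corollary \ref{cor_near}]
The algebraically closed exponential fields satisfying $(F)$ form an elementary class. Its theory $T$ is complete, decidable and stable. Modulo $T$, every formula is a Boolean combination of existential formulas.
\end{theoremi}

\noindent A free algebraically closed exponential field is obtained by alternately adjoining independent exponentials and taking algebraic closures; see Definition \ref{def_free}. Such free constructions go back to van den Dries \cite{vdD84}, Macintyre \cite{Mac91} and Kirby \cite{Kir13}.

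\begin{theoremi}[Corollary \ref{cor_free}]
All free algebraically closed exponential fields are models of $T$. Hence they are elementarily equivalent, whatever the number of generators. The field $\CC$ expands to a model of $T$.
\end{theoremi}

\noindent There are also models whose exponential is the restriction of an entire function. For $\tau\in\CC^\times$, let $\EE_\tau$ be the smallest algebraically closed subfield of $\CC$ that is closed under $E(x):=e^{\tau x}$, equipped with this map.

\begin{theoremi}[Theorem \ref{thm_complex}]
For all but countably many $\tau$, the exponential field $\EE_\tau$ is decidable and stable. If Schanuel's conjecture holds, then so is $\EE_1$.
\end{theoremi}

\noindent We do not solve Tarski's problem. In fact, $\RR$ carries a decidable exponential map if and only if $\RR_{\exp}$ is decidable (Observation \ref{obs_real}). The exponential of a model of $T$ is injective and not surjective. A stable exponential is never surjective, and an injective one is never superstable (Observation \ref{obs_limits}).

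Our argument has a parallel in Chini's work on generic endomorphisms of definable vector spaces \cite{Chi25,Chi26}. He shows that if linear and algebraic independence agree in the vector space, which is his condition $(V)$, then extension problems for the endomorphism split into ``atomic'' problems in one variable \cite[Definition 3.1 and Theorem 3.9]{Chi26}. An injective exponential is an isomorphism of $\QQ$-vector spaces $K\to\Image(E)$, and $(F)$ implies the analogue of $(V)$ for $\Image(E)$. Chini's theorems do not apply directly, since $\QQ$-linear independence in the additive group fails his definability condition $(\mathrm{H4})$. We work with freeness rather than genericity, but also have a reduction to atomic problems. Two further steps are needed, and both use a finite symmetry group: a finiteness theorem for exponential equations (Theorem \ref{thm_key} and Corollary \ref{cor_finite}) and a construction of generic elements (Lemma \ref{lem_generic}).

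Strong substructures and the back-and-forth between them come from Hrushovski's amalgamation method \cite{Hru93}, which Zilber brought to exponential fields. We use no predimension. Our notion of strength is modeled on the confined configurations of Hall \cite{Hal43} and their use by Hyttinen and Paolini for free projective planes \cite{HP21}. Non-degenerate linear relations play the same role here as in the work of van den Dries and G\"unayd\i n \cite{vdDG06}, which covers the reduct $(K,\Image(E))$.

\section{Preliminary Results}

\subsection{The setting}

We work in the language $\{0,1,+,-,\cdot,E\}$. Rational numbers are definable, and we use them as constants. Unless stated otherwise, $K$ and $K'$ are algebraically closed exponential fields. A \emph{subspace} is a $\QQ$-subspace of the additive group, and $\Span{\ux}$ is the subspace spanned by $\ux$. Linear independence over a subspace $A$ means $\QQ$-linear independence modulo $A$. For $q\in\QQ^n$ we write $q\cdot\ux:=\sum_i q_ix_i$. For a subspace $A$ we set
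$$F_A:=\QQ(A\cup E(A)).$$

\begin{definition}
An \textbf{embedding} of a subspace $A\subseteq K$ into $K'$ is a field embedding $f\colon F_A\to K'$ with $f(E(a))=E(f(a))$ for all $a\in A$.
\end{definition}

\noindent In this situation $f(F_A)=F_{f(A)}$.

\begin{lemma}\label{lem_extend}
Let $f$ be an embedding of $A$ into $K'$, let $\ux\in K^n$ be linearly independent over $A$, and let $g\colon F_A(\ux)\to K'$ be a field embedding extending $f$. Suppose that $E(\ux)$ is algebraically independent over $F_A(\ux)$ and that $E(g(\ux))$ is algebraically independent over $g(F_A(\ux))$. Then $g$ extends to an embedding of $A+\Span{\ux}$.
\end{lemma}
\begin{proof}
The map $q\mapsto E(q\cdot\ux)$ identifies $F_{A+\Span{\ux}}$ with the fraction field of the group algebra of $\QQ^n$ over $F_A(\ux)$. The same holds in $K'$. So we may send $E(q\cdot\ux)$ to $E(q\cdot g(\ux))$.
\end{proof}

\subsection{Supports}

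\begin{definition}
Let $X$ be a subspace and $L$ a subfield of $K$. A \textbf{relation} in $X$ over $L$ is an equation
$$\sum\nolimits_{i\in I}c_iE(u_i)=0$$
with $I$ finite and non-empty, $c_i\in L$, and exponents $u_i\in X$, which need not be distinct. It is \textbf{non-degenerate} if no subsum over a non-empty proper subset of $I$ vanishes. The \textbf{support} $S_L(X)\subseteq X$ is the span of all differences $u_i-u_j$ of two exponents of a non-degenerate relation in $X$ over $L$. We set $S(X):=S_{\QQ(X)}(X)$.
\end{definition}

\noindent Every relation can be partitioned into non-degenerate ones. If $Y\subseteq X$, then $S(Y)\subseteq S(X)$. If $f$ is an embedding of $X$, then $f(S(X))=S(f(X))$.

\begin{lemma}\label{lem_support}
For subspaces $Y\subseteq X$ and a subfield $L$, the following are equivalent:
\begin{enumerate}[(i)]
\item $S_L(X)\subseteq Y$.
\item If a tuple $\ux$ in $X$ is linearly independent over $Y$, then $E(\ux)$ is algebraically independent over $L(E(Y))$.
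\end{enumerate}
\end{lemma}
\begin{proof}
Assume (i), and suppose $\sum_m a_mE(m\cdot\ux)=0$, where $m$ ranges over a finite subset of $\ZZ^n$ and $a_m\in L(E(Y))$. After clearing denominators, each $a_m$ is an $L$-linear combination of elements of $E(Y)$. Expanding gives a relation in $X$ over $L$, and different $m$ contribute exponents in different cosets of $Y$. By (i), each non-degenerate part of this relation has its exponents in a single coset. Hence every $a_m$ is $0$.

Assume (ii), and take a non-degenerate relation in $X$ over $L$. Choose $\ux$ in $X$, linearly independent over $Y$, such that all exponents lie in $Y+\ZZ x_1+\dots+\ZZ x_n$. The relation is a Laurent polynomial equation for $E(\ux)$ over $L(E(Y))$. By (ii), the subsum belonging to each coset of $Y$ vanishes. So only one coset occurs.
\end{proof}

\noindent A hyperplane $H$ of $X$, that is, a subspace of codimension $1$, is called \textbf{free} if $S(X)\subseteq H$. By Lemma \ref{lem_support}, this holds if and only if $E(x)$ is transcendental over $\QQ(X\cup E(H))$ for one, or equivalently every, $x\in X\setminus H$.

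\subsection{Strong subspaces and rigid systems}

\begin{definition}
A subspace $X\supseteq A$ is \textbf{confined} over $A$ if $\dim(X/A)<\infty$ and $X=A+S(X)$. Given subspaces $A\subseteq B$, we write $A\strong B$ if the only subspace of $B$ confined over $A$ is $A$ itself. We call $A$ \textbf{strong} if $A\strong K$. An embedding $f$ of $A$ into $K'$ is \textbf{strong} if $f(A)\strong K'$.
\end{definition}

\noindent Thus a finite-dimensional extension of $A$ is confined exactly when it has no free hyperplane containing $A$. The following formulas detect this.

\begin{definition}
A \textbf{rigid system} is a quantifier-free formula $\varphi(\ux;\uz)$, with $\ux=(x_1,\dots,x_n)$ and $n\geq1$, which states that each of finitely many equations
$$\sum\nolimits_{i\in I_k}\rho_{k,i}(\ux,\uz)\,E(q_{k,i}\cdot\ux)=0$$
holds and is non-degenerate. Here $\rho_{k,i}\in\QQ[\ux,\uz]$ and $q_{k,i}\in\QQ^n$, and we require that the differences $q_{k,i}-q_{k,j}$ together span $\QQ^n$.
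\end{definition}

\noindent For example, $E(x)=x-z$ is equivalent to a rigid system, with exponents $x$ and $0$.

\begin{lemma}\label{lem_rigid}
Let $A$ be a subspace.
\begin{enumerate}[(i)]
\item If $\ux$ solves a rigid system with parameters in $F_A$, then $A+\Span{\ux}$ is confined over $A$.
\item If $X\neq A$ is confined over $A$, then every basis $\ux$ of $X$ over $A$ solves a rigid system with parameters in $A\cup E(A)$.
\end{enumerate}
Hence $A$ is strong if and only if all solutions of rigid systems with parameters in $F_A$ have their entries in $A$. It suffices to check this for parameters in $A\cup E(A)$.
\end{lemma}
\begin{proof}
For (i), set $X:=A+\Span{\ux}$, $Y:=A+S(X)$ and $L:=\QQ(X\cup E(A))$. We have $L(E(Y))=\QQ(X)(E(Y))$, so applying Lemma \ref{lem_support} in both directions gives $S_L(X)\subseteq Y$. The equations of the system are non-degenerate relations in $X$ over $L$. Therefore all $(q_{k,i}-q_{k,j})\cdot\ux$ lie in $Y$, and $X=Y$.

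For (ii), choose finitely many non-degenerate relations in $X$ over $\QQ(X)$ whose differences of exponents span $X$ over $A$. Clear denominators, so that the coefficients are polynomials in $\ux$ and elements of $A$. Write each exponent as $a+q\cdot\ux$ with $a\in A$, and move $E(a)$ into the coefficient. The result is a rigid system.
\end{proof}

\begin{lemma}\label{lem_strong}
The following hold for subspaces of $K$:
\begin{enumerate}[(i)]
\item If $X$ is confined over $A$ and $A\subseteq B$, then $B+X$ is confined over $B$. The relation $\strong$ is transitive.
\item A directed union of strong subspaces is strong.
\item The union $\cl(A)$ of all subspaces confined over $A$ is the smallest strong subspace containing $A$.
\item If $A$ is strong and $x\notin A$, then $E(x)$ is transcendental over $F_A(x)$.
\item If $A$ is strong and $A\subseteq B\subseteq F_A^\alg$, then $B$ is strong. Moreover, if $\ub$ in $B$ is linearly independent over $A$, then $E(\ub)$ is algebraically independent over $F_A^\alg$.
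\end{enumerate}
\end{lemma}
\begin{proof}
(i) We have $B+X=B+S(X)\subseteq B+S(B+X)$. If $A\strong B\strong C$ and $X\subseteq C$ is confined over $A$, this yields $X\subseteq B$, and then $X=A$.

(ii) This follows from Lemma \ref{lem_rigid}, as a rigid system has finitely many parameters.

(iii) Since $S$ is monotone, the sum of two subspaces confined over $A$ is confined over $A$. So the union is directed. Suppose $\ux$ solves a rigid system with parameters in $F_X$, where $X$ is confined over $A$. Then $X':=X+\Span{\ux}$ satisfies $X'=X+S(X')=A+S(X')$, and so $X'\subseteq\cl(A)$. Hence $\cl(A)$ is strong. Minimality follows from (i).

(iv) The subspace $A+\QQ x$ is not confined over $A$, so $A$ is a free hyperplane of it.

(v) By (ii) and induction, the first assertion reduces to the case $B=A+\QQ b$ with $b\notin A$. Suppose $X\neq B$ is confined over $B$, and put $H:=A+S(X)$. Then $X=H+\QQ b$, and $H\neq X$ because $A$ is strong. So $H$ is a free hyperplane of $X$ not containing $b$. Since $X\neq B$, we have $H\neq A$, so $H$ has a free hyperplane $H'\supseteq A$.

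Take $x\in H\setminus H'$. The element $E(x)$ is transcendental over $\QQ(H\cup E(H'))$, and hence over its algebraic extension $L:=\QQ(X\cup E(H'))$. Also $E(b)$ is transcendental over $\QQ(X\cup E(H))\supseteq L(E(x))$. By exchange, $E(x)$ is transcendental over $L(E(b))$. Thus $H'+\QQ b$ is a free hyperplane of $X$ containing $B$, a contradiction.

For the second assertion, apply (iv) successively to the strong subspaces $A+\Span{b_1,\dots,b_i}$.
\end{proof}

\section{The axioms and a finiteness theorem}

\subsection{The theory $T$}

\begin{definition}
The theory $T$ consists of the axioms of algebraically closed exponential fields and the sentence
$$\forall\ux:\varphi(\ux)\rightarrow\ux=\underline{0}$$
for every rigid system $\varphi(\ux)$ without parameters.
\end{definition}

\noindent This set of axioms is recursive.

\begin{lemma}\label{lem_axioms}
We have $K\models T$ if and only if $0\strong K$, if and only if $K$ satisfies $(F)$.
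\end{lemma}
\begin{proof}
The first equivalence is Lemma \ref{lem_rigid} for $A=0$. For the second, let $x_1,\dots,x_n$ be a basis of $X$ and $H:=\Span{x_1,\dots,x_{n-1}}$. The field $\QQ(X\cup E(H))$ is algebraic over the field in $(F)$. So $(F)$ says that every finite-dimensional $X\neq0$ has a free hyperplane.
\end{proof}

\begin{remark}\label{rem_V}
In a model of $T$, linearly independent elements have algebraically independent exponentials. This is the analogue of condition $(V)$ of \cite{Chi26}. In particular, $E$ is injective.
\end{remark}
\begin{proof}
Take a non-degenerate relation over $\QQ$ and divide it by one of its exponentials. The span $Y$ of the resulting exponents satisfies $S(Y)=Y$, so $Y=0$. Hence $S_\QQ(K)=0$, and Lemma \ref{lem_support} applies.
\end{proof}

\begin{definition}\label{def_free}
Let $Y\subseteq K$ be an algebraically independent set, possibly empty. Put
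$$K_{-1}:=0,\qquad K_0:=\QQ(Y)^\alg,\qquad K_{n+1}:=K_n(E(K_n))^\alg\quad(n\geq0).$$
We call $K$ \textbf{free} on $Y$ if $K=\bigcup_nK_n$ and, for every $n\geq0$ and every tuple $\ux$ in $K_n$ linearly independent over $K_{n-1}$, the tuple $E(\ux)$ is algebraically independent over $K_n$.
\end{definition}

\noindent Such a field exists for $Y$ of any cardinality. Given $K_n$ and $E\colon K_{n-1}\to K_n^\times$, choose a complement $V$ of $K_{n-1}$ in $K_n$. Let $K_{n+1}$ be an algebraic closure of the fraction field of the group algebra $K_n[V]$, and let $E$ send $v\in V$ to the corresponding group element.

\begin{lemma}\label{lem_free}
If $K$ is free on $Y$, then every subspace $A\subseteq K_0$ is strong. In particular, $K\models T$.
\end{lemma}
\begin{proof}
Let $X$ be confined over $A$, and let $n\geq0$ be least with $X\subseteq K_n$. Lemma \ref{lem_support} gives $S(K_n)\subseteq K_{n-1}$, so $X\subseteq A+K_{n-1}$. If $n\geq1$, this contradicts the choice of $n$. Hence $n=0$ and $X=A$.
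\end{proof}

\subsection{Rigid systems with parameters}

The axioms concern only systems without parameters. To handle parameters, we take many independent solutions and apply the axioms to their differences. The case $P=0$ of the next theorem is used for completeness, and the general case for stability.

\begin{theorem}\label{thm_key}
Let $K\models T$ and $P\strong K$. Suppose $(C,P\cap C)\prec(K,P)$ in the language with a predicate for $P$. Then $P+C\strong K$.
\end{theorem}
\begin{proof}
Suppose not. By Lemma \ref{lem_rigid}, some $\ux\in K^n$, with $n\geq1$ and linearly independent over $P+C$, solves a rigid system with parameters in $(P+C)\cup E(P+C)$. Since $C$ is a subfield closed under $E$, we may write this system as
$$\varphi(\ux;\uc,\up,E(\up))$$
with $\uc\in C^s$ and $\up$ a tuple in $P$. Set $N:=s+2n+2$.

In an elementary extension $(K^*,P^*)$, take a coheir sequence $(\up_i\ux_i)_{1\leq i\leq N}$ in the type of $\up\,\ux$ over $C$. So, for each $i$, the type of $(\up_j\ux_j)_{j>i}$ over $C\up_i\ux_i$ is finitely satisfiable in $C$. By the last sentence of Lemma \ref{lem_rigid}, being strong is expressed by first-order sentences about the pair. Hence $P^*\strong K^*$.

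\begin{subclaim}
The tuple $\ux_1\dots\ux_N$ is linearly independent over $P^*$. Every permutation of the blocks $\up_i\ux_i$ extends to an embedding of their span onto itself.
\end{subclaim}
\begin{proof}
Suppose $\sum_{j\geq i}q_j\cdot\ux_j\in P^*$ with $q_i\neq0$. Finite satisfiability gives $c\in C$ with $q_i\cdot\ux_i+c\in P^*$. Then $q_i\cdot\ux+c\in P$, contrary to the choice of $\ux$.

Let $L_i$ be the field generated by $C$ and $F_{\Span{\up_i\ux_i}}$. Its elements are definable over $C\up_i\ux_i$. As the blocks have the same type over $C$, the fields $L_i$ are canonically isomorphic over $C$. If elements of $L_i$ satisfy a non-trivial linear equation with coefficients in $L_{i+1}\cdots L_N$, then by finite satisfiability they satisfy one with coefficients in $C$. So the compositum $L_1\cdots L_N$ is the fraction field of $L_1\otimes_C\dots\otimes_CL_N$. Permuting the factors gives automorphisms of this field. They commute with $E$ on each $\Span{\up_i\ux_i}$, and hence on the sum of these spaces.
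\end{proof}

Let $D:=\Span{\up_1,\dots,\up_N}$ and $W:=\{w\in\QQ^N:\sum_iw_i=0\}$. By the claim, we may identify $\QQ^n\otimes W$ with
$$Z:=\Big\{\sum\nolimits_iq_i\cdot\ux_i\;:\;q_i\in\QQ^n,\ \sum\nolimits_iq_i=0\Big\},$$
and $Z\cap P^*=0$. Put $X:=D\oplus Z$. This space is not confined over $D$, since otherwise $P^*+X\neq P^*$ would be confined over $P^*$. Thus $D+S(X)$ is a proper subspace of $X$. By the claim, it is invariant under the symmetric group on $N$ letters. The representation $W$ of this group is absolutely irreducible, so every invariant subspace of $\QQ^n\otimes W$ has the form $U\otimes W$. Consequently, there is a hyperplane $U$ of $\QQ^n$ with
$$S(X)\subseteq Y:=D\oplus(U\otimes W).$$

Fix $q\in\QQ^n\setminus U$. The elements $q\cdot(\ux_i-\ux_1)$, for $2\leq i\leq N$, are linearly independent over $Y$. By Lemma \ref{lem_support}, their exponentials $e_2,\dots,e_N$ are algebraically independent over $L:=\QQ(X\cup E(Y))$. On the other hand,
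$$L':=L(\uc,\ux_1,E(\ux_1))^\alg$$
has transcendence degree at most $s+2n=N-2$ over $L$. We reach a contradiction by showing that all $e_i$ lie in $L'$.

Fix $i$. The field $L'$ contains $\uc$, $\up_i$, $E(\up_i)$ and $\ux_i$. For $u\in U$ it also contains
$$E(u\cdot\ux_i)=E(u\cdot(\ux_i-\ux_1))\,E(u\cdot\ux_1).$$
The equations of $\varphi(\ux_i;\uc,\up_i,E(\up_i))$ are non-degenerate relations over $L'$, so $S_{L'}(\Span{\ux_i})=\Span{\ux_i}$. This is not contained in the hyperplane $\{u\cdot\ux_i:u\in U\}$. By Lemma \ref{lem_support}, $E(q\cdot\ux_i)$ is algebraic over $L'$ and therefore lies in $L'$. Hence $e_i\in L'$.
\end{proof}

\begin{corollary}\label{cor_finite}
The following hold:
\begin{enumerate}[(i)]
\item If $C\prec K\models T$, then $C\strong K$. In particular, $\cl(A)$ is countable for every countable subspace $A\subseteq K$.
\item For every rigid system $\varphi(\ux;\uz)$ there is $N_\varphi<\omega$ such that $\varphi(\ux;\ud)$ has at most $N_\varphi$ solutions for all $K\models T$ and all $\ud$ in $K$.
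\end{enumerate}
\end{corollary}
\begin{proof}
Point (i) is Theorem \ref{thm_key} with $P=0$, together with the L\"owenheim--Skolem theorem. If $\varphi(\ux;\ud)$ had infinitely many solutions in $K$, it would have a new solution in an elementary extension. This contradicts (i) and Lemma \ref{lem_rigid}. The uniform bound follows by compactness.
\end{proof}

\section{Completeness and stability}

\subsection{Atomic extensions}

We first use Corollary \ref{cor_finite} to describe strong embeddings by a partial type.

\begin{definition}
Let $B$ be a subspace of a model of $T$. The set $\Sigma_B$, in the variables $(v_d:d\in F_B)$, consists of:
\begin{enumerate}[(a)]
\item the quantifier-free diagram of the field $F_B$, and the equations $E(v_b)=v_{E(b)}$ for $b\in B$;
\item for every rigid system $\varphi(\ux;\uz)$ and every $\ud$ in $F_B$, the formula
$$\forall\ux:\varphi(\ux;v_{\ud})\rightarrow\bigvee\nolimits_{\ue}\ux=v_{\ue},$$
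where $\ue$ ranges over the finitely many solutions of $\varphi(\ux;\ud)$ with entries in $B$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem_type}
A map $f\colon F_B\to K$ realizes $\Sigma_B$ if and only if it is a strong embedding of $B$.
\end{lemma}
\begin{proof}
Part (a) says that $f$ is an embedding. An embedding maps the solutions of $\varphi(\ux;\ud)$ in $B$ onto the solutions of $\varphi(\ux;f(\ud))$ in $f(B)$. So (b) says that all solutions of the latter system lie in $f(B)$. Now apply Lemma \ref{lem_rigid}.
\end{proof}

\noindent Note that $B$ itself is not assumed to be strong. Call an extension $A\subsetneq A+\QQ x$ \textbf{atomic} if $E(x)$ is transcendental over $F_A(x)$. There are two kinds, depending on whether $x$ is algebraic over $F_A$. Lemma \ref{lem_strong}(v) deals with the algebraic kind. The next lemma realizes the other kind, although $T$ has no axiom that provides new generators.

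\begin{lemma}\label{lem_generic}
Let $K\models T$ be $\aleph_1$-saturated and let $A\strong K$ be countable. Then there is $x\in K$, transcendental over $F_A$, with $A+\QQ x\strong K$.
\end{lemma}
\begin{proof}
We obtain $x$ as a limit of long sums of Galois conjugate exponentials. We begin by enlarging $A$ so that suitable Galois extensions exist.

\begin{subclaim}
There are a countable algebraically closed subfield $B\supseteq A$ with $B\strong K$ and an element $t\in F_B$ such that $1+t$ is not a $p$-th power in $F_B$ for any prime $p$.
\end{subclaim}
\begin{proof}
Pick $a\in K\setminus A$ and let $B':=\cl(A+\QQ a)$, which is countable. Let $X$ be confined over $A+\QQ a$. Since $X$ is not confined over $A$, the space $A+S(X)$ is a free hyperplane of $X$ not containing $a$. So $E(a)$ is transcendental over $\QQ(X)$, and in particular $E(a)\notin X$. This shows $E(a)\notin B'$.

Set $B:=F_{B'}^\alg$, and write $B=B'\oplus V$. Then $V\neq0$, as $E(a)\in B$. By Lemma \ref{lem_strong}(v), $B$ is strong and $F_B$ is the fraction field of the group algebra $B[V]$. Let $v_1,v_2,\dots$ be a finite or infinite basis of $V$, and put $t:=E(v_1)$. The field $F_B$ is the directed union of the rational function fields $B(E(v_1/k),\dots,E(v_r/k))$. In each of them, $1+t=1+E(v_1/k)^k$ is a non-constant squarefree polynomial, and hence not a $p$-th power.
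\end{proof}

\begin{subclaim}\label{claim_approx}
For every prime $p$ there is $x_p\in K$ with the following properties:
\begin{enumerate}[(i)]
\item $x_p$ and $E(x_p)$ are algebraically independent over $F_B$.
\item If $\varphi$ is a rigid system with $N_\varphi<p$ and $\ud$ is in $F_{B+\QQ x_p}$, then all solutions of $\varphi(\ux;\ud)$ have their entries in $B+\QQ x_p$.
\end{enumerate}
\end{subclaim}
\begin{proof}
Choose $c\in K$ with $c^p=1+t$ and a primitive $p$-th root of unity $\zeta\in B$. The extension $F_B(c)/F_B$ has degree $p$, and it has an automorphism $\sigma$ with $\sigma(c)=\zeta c$. The subspace $C:=\QQ(\zeta)c$ has dimension $p-1$, and $C\cap B=0$. By Lemma \ref{lem_strong}(v), $B+C$ is strong, and the exponentials of any basis of $C$ are algebraically independent over $F_B(c)$. With $t_i:=E(\zeta^ic)$, define
$$x_p:=\sum\nolimits_{i=0}^{p-1}t_i=t_0+\dots+t_{p-2}+(t_0\cdots t_{p-2})^{-1}.$$
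This element of $F_{B+C}$ is transcendental over $F_B$, so it does not lie in $B+C$. By Lemma \ref{lem_strong}(iv), $E(x_p)$ is transcendental over $F_{B+C}$. This proves (i).

By Lemma \ref{lem_strong}(v), the subspace $B_p:=B\oplus C\oplus\QQ x_p$ is strong. Lemma \ref{lem_extend} extends $\sigma$ to an embedding of $B+C$ onto itself. This extension permutes the $t_i$, so it fixes $x_p$. Applying Lemma \ref{lem_extend} again, we extend $\sigma$ to an embedding of $B_p$ onto itself. It fixes $F_{B+\QQ x_p}$ pointwise. On $B_p$ it has order $p$, and its fixed space is $B+\QQ x_p$.

The solutions of $\varphi(\ux;\ud)$ have their entries in $B_p$ by Lemma \ref{lem_rigid}, and $\sigma$ permutes them. There are fewer than $p$ solutions, so each is fixed. This proves (ii).
\end{proof}

By Lemma \ref{lem_extend}, there is an embedding $f_p$ of $B+\QQ x_2$ that fixes $F_B$ pointwise and sends $x_2$ to $x_p$. By Claim \ref{claim_approx}(ii), each formula of $\Sigma_{B+\QQ x_2}$ is satisfied by $f_p$ for all sufficiently large $p$. Saturation and Lemma \ref{lem_type} give a strong embedding $f$ of $B+\QQ x_2$ that fixes $F_B$ pointwise. Put $x:=f(x_2)$. Then $B+\QQ x\strong K$, and $x,E(x)$ are algebraically independent over $F_B$.

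By transitivity, it remains to show $A+\QQ x\strong B+\QQ x$. A proper finite-dimensional extension of $A+\QQ x$ inside $B+\QQ x$ has the form $Y+\QQ x$ with $A\subsetneq Y\subseteq B$. Choose a free hyperplane $H\supseteq A$ of $Y$ and $y\in Y\setminus H$. Then $E(y)$ remains transcendental over $\QQ(Y\cup E(H))(x,E(x))$. So $H+\QQ x$ is a free hyperplane of $Y+\QQ x$.
\end{proof}

\noindent As in \cite[Theorem 3.9]{Chi26}, the general extension problem now reduces to the atomic ones.

\begin{lemma}\label{lem_rich}
Let $A\strong B$ be countable subspaces of a model of $T$, and let $K\models T$ be $\aleph_1$-saturated. Every strong embedding $f$ of $A$ into $K$ extends to a strong embedding of $B$ into $K$.
\end{lemma}
\begin{proof}
First suppose that $\dim(B/A)$ is finite, and use induction on this dimension. If $B\neq A$, then $B$ has a free hyperplane $H\supseteq A$. By induction, we may assume that $f$ is already a strong embedding of $H$. Write $B=H+\QQ x$, which is an atomic extension.

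If $x$ is algebraic over $F_H$, let $g\colon F_H(x)\to K$ be any field embedding extending $f$. Then $f(H)+\QQ g(x)$ is strong by Lemma \ref{lem_strong}(v). If $x$ is transcendental over $F_H$, Lemma \ref{lem_generic} provides an extension $g$ with the same property. In both cases $g(x)\notin f(H)$, so $E(g(x))$ is transcendental over $g(F_H(x))$ by Lemma \ref{lem_strong}(iv). Lemma \ref{lem_extend} now extends $g$ to a strong embedding of $B$.

In general, every finite subset of $\Sigma_B$ is contained in $\Sigma_X$ for some $X$ with $A\subseteq X\subseteq B$ and $\dim(X/A)<\infty$. Indeed, it suffices that $F_X$ contains all the elements mentioned and that $X$ contains those lying in $B$. By the finite-dimensional case, $\Sigma_B\cup\{v_d=f(d):d\in F_A\}$ is finitely satisfiable in $K$. We conclude by saturation and Lemma \ref{lem_type}.
\end{proof}

\subsection{Completeness and its consequences}

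\begin{theorem}\label{thm_complete}
Let $K,K'\models T$ and $A\strong K$. Then every strong embedding of $A$ into $K'$ is a partial elementary map. The theory $T$ is complete and decidable.
\end{theorem}
\begin{proof}
By Corollary \ref{cor_finite}(i) and transitivity, we may pass to elementary extensions and assume that $K$ and $K'$ are $\aleph_1$-saturated. Consider the family of all strong embeddings of countable strong subspaces of $K$ into $K'$. It contains the embedding of the subspace $0$, by Lemma \ref{lem_axioms}.

Let $f$ in this family be an embedding of $A_0$, and let $c\in K$. Choose a countable $C\prec K$ containing $A_0$ and $c$. Then $A_0\strong C\strong K$, and Lemma \ref{lem_rich} extends $f$ to a member of the family defined on $C$. This extension is an embedding of exponential fields, so $f$ preserves quantifier-free formulas. The same argument applies to $f^{-1}$. Thus the family is a non-empty back-and-forth system. Its members are elementary, and $K\equiv K'$.

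Now let $A\strong K$ be arbitrary and let $f$ be a strong embedding of $A$. Any finite subset of $F_A$ lies in $F_{A_0}$, where $A_0:=\cl(\Span{\ua})\subseteq A$ for some finite tuple $\ua$ in $A$. The space $A_0$ is countable, and $f(A_0)\strong f(A)\strong K'$. So the restriction of $f$ to $F_{A_0}$ belongs to the family, and $f$ is elementary.

Finally, $T$ is consistent by Lemma \ref{lem_free}. Being complete and recursively axiomatized, it is decidable.
\end{proof}

\begin{corollary}\label{cor_free}
The following hold:
\begin{enumerate}[(i)]
\item An inclusion $M\subseteq K$ of models of $T$ is elementary if and only if $M\strong K$.
\item All free algebraically closed exponential fields have the theory $T$. If $K$ is free on $Y$, then the algebraically closed exponential subfield generated by any subset of $Y$ is an elementary substructure.
\item Every algebraically closed field of characteristic $0$ and infinite transcendence degree, in particular $\CC$, expands to a model of $T$.
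\end{enumerate}
\end{corollary}
\begin{proof}
Point (i) follows from Corollary \ref{cor_finite} and Theorem \ref{thm_complete}. For (ii), the span $A_0$ of a subset of $Y$ is strong by Lemma \ref{lem_free}. The generated subfield is the union of the spaces $A_{n+1}:=F_{A_n}^\alg$, so it is strong by Lemma \ref{lem_strong}. It inherits $(F)$, and (i) applies. For (iii), note that a free field on an infinite set $Y$ has transcendence degree $|Y|$.
\end{proof}

\begin{corollary}\label{cor_near}
Modulo $T$, every formula is equivalent to a Boolean combination of existential formulas.
\end{corollary}
\begin{proof}
Let $\ua$ and $\ua'$ be finite tuples in $\aleph_1$-saturated models $K$ and $K'$ that satisfy the same existential formulas. By compactness, it suffices to show that they have the same type. Put $A:=\Span{\ua}$ and $A':=\Span{\ua'}$. By saturation, there are embeddings $f$ of $\cl(A)$ into $K'$ and $g$ of $\cl(A')$ into $K$ with $f(\ua)=\ua'$ and $g(\ua')=\ua$. Embeddings preserve confined extensions, so $f(\cl(A))\subseteq\cl(A')$ and $g(\cl(A'))\subseteq\cl(A)$.

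The map $f\circ g$ fixes $F_{A'}$ pointwise. Hence it permutes the finite solution set of each rigid system with parameters in $F_{A'}$. The entries of these solutions span $\cl(A')$ over $A'$, by Lemma \ref{lem_rigid}. Therefore $f(\cl(A))=\cl(A')$, and $f$ is elementary by Theorem \ref{thm_complete}.
\end{proof}

\subsection{Stability}

\begin{theorem}\label{thm_stable}
The theory $T$ is stable. In particular, no model of $T$ interprets the ring $\ZZ$ or the field $\QQ$.
\end{theorem}
\begin{proof}
Let $M\models T$, and let $K\succ M$ realize all $1$-types over $M$. For each $c\in K$, choose a countable $(C,C_0)\prec(K,M)$ with $c\in C$. By Corollary \ref{cor_finite} and Theorem \ref{thm_key}, we have $M+C\strong K$. By elementarity, the fields $C$ and $M$ are linearly disjoint over $C_0$. Both are closed under $E$, so $F_{M+C}$ is their compositum, which is the fraction field of $M\otimes_{C_0}C$.

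Suppose $c'\in K$ gives a pair $(C',C_0)$ with the same $C_0$, and that there is an isomorphism of exponential fields $h\colon C\to C'$ over $C_0$ with $h(c)=c'$. Then $\operatorname{id}_M\otimes h$ induces an embedding of $M+C$ onto $M+C'$. By Theorem \ref{thm_complete}, $c$ and $c'$ have the same type over $M$.

There are at most $|M|^{\aleph_0}$ choices of $C_0$. For each, there are at most $2^{\aleph_0}$ isomorphism types of $(C,c)$ over $C_0$. So there are at most $|M|^{\aleph_0}$ complete $1$-types over $M$, and $T$ is stable.
\end{proof}

\section{The complex and the real exponential}

\subsection{Models inside $\CC$}

We need one consequence of Ax's theorem \cite{Ax71}. The field $C_0$ below is the field of exponentially algebraic numbers.

\begin{fact}[see Theorem 1.2 in \cite{Kir10}]\label{fact_ax}
There is a countable algebraically closed subfield $C_0\subseteq\CC$ with the following property. If $r\geq1$ and $z_1,\dots,z_r\in\CC$ are $\QQ$-linearly independent modulo $C_0$, then $C_0(z_1,\dots,z_r,e^{z_1},\dots,e^{z_r})$ has transcendence degree at least $r+1$ over $C_0$.
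\end{fact}

\noindent The idea of replacing Schanuel's conjecture by a generic parameter is taken from \cite{BKW10,JS11}. That Schanuel's conjecture implies freeness is well known; compare \cite{Mac91,Kir13}.

\begin{theorem}\label{thm_complex}
If $\tau\in\CC\setminus C_0$, then $\EE_\tau$ is free on the empty set, and hence decidable and stable. If Schanuel's conjecture holds, the same is true for $\tau=1$.
\end{theorem}
\begin{proof}
Define $K_n\subseteq\EE_\tau$ as in Definition \ref{def_free}, with $Y=\varnothing$. Then $\EE_\tau=\bigcup_nK_n$, and $K_n=\QQ(E(K_{n-1}))^\alg$ for $n\geq0$. It therefore suffices to show that linearly independent elements of $\EE_\tau$ have algebraically independent exponentials.

Call a linearly independent tuple $\ux=(x_1,\dots,x_r)$, with $r\geq1$, \emph{full} if it is algebraic over $\QQ(E(\ux))$. By induction on $n$, every linearly independent tuple in $K_n$ extends to a full tuple in $K_n$. So we need only consider full tuples. For $\tau=1$, Schanuel's conjecture says that $\QQ(\ux,E(\ux))$ has transcendence degree at least $r$, and we are done.

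Now let $\tau\notin C_0$. We show by induction on $n\geq-1$ that $(\tau,E(\ux))$ is algebraically independent over $C_0$ for every linearly independent tuple $\ux$ in $K_n$. For $n=-1$ the tuple is empty and this is clear. Let $n\geq0$ and let $\ux$ in $K_n$ be full. By the induction hypothesis, $\tau$ is transcendental over $C_0(K_n)$. Hence $\tau K_n\cap C_0=0$, and $\tau\ux$ is linearly independent modulo $C_0$. By Fact \ref{fact_ax}, the field $C_0(\tau\ux,E(\ux))$ has transcendence degree at least $r+1$ over $C_0$. Since $\ux$ is full, this field is contained in $C_0(\tau,E(\ux))^\alg$. This completes the induction.
\end{proof}

\subsection{Limitations and questions}

Corollary \ref{cor_free} gives a decidable exponential map on $\CC$. The corresponding question for $\RR$ is Tarski's problem itself, even if discontinuous maps are allowed.

\begin{observation}\label{obs_real}
If $E$ is any non-trivial exponential map on $\RR$, then $(\RR,+,\cdot,E)$ defines the usual exponential function without parameters. Hence $\RR$ carries a decidable exponential map if and only if $\RR_{\exp}$ is decidable.
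\end{observation}
\begin{proof}
The image of $E$ is a non-trivial divisible subgroup of $\RR_{>0}$, so it is dense in $\RR_{>0}$. Let $D$ be the set of all $a$ for which the closure of $\{(E(x),E(ax)):x\in\RR\}$ in $\RR_{>0}^2$ is the graph of a continuous function $f_a\colon\RR_{>0}\to\RR_{>0}$. This set is definable. It contains $\QQ$, and $f_a(y)=y^a$ for $a\in\QQ$. Every $f_a$ is a continuous homomorphism, so $f_a(y)=y^s$ with $s=f_a'(1)$. Hence the closure of $\{(f_a'(1),f_a(2)):a\in D\}$ is the graph of $s\mapsto2^s$. From this function one defines $\exp$.
\end{proof}

\noindent In the next statement, $K$ need not be algebraically closed. Together with Remark \ref{rem_V}, it shows that $T$ is strictly stable.

\begin{observation}\label{obs_limits}
Let $K$ be an exponential field.
\begin{enumerate}[(i)]
\item If $\Image(E)$ contains a root of unity other than $1$, for instance if $E$ is surjective, then $K$ has the strict order property.
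\item If $E$ is injective, then $K$ is not superstable.
\end{enumerate}
\end{observation}
\begin{proof}
For (i), let $E(u)$ have order $m>1$. The definable ring $R:=\{r\in K:r\Ker(E)\subseteq\Ker(E)\}$ does not contain $1/m$, because $mu\in\Ker(E)$ and $u\notin\Ker(E)$. So the uniformly definable ideals $m^kR$ form an infinite strictly descending chain.

For (ii), suppose that $K$ is superstable. Then $K$ is algebraically closed by \cite{CS80}, so the torsion-free group $\Image(E)$ has infinite index in $K^\times$. The Lascar inequalities give $U(\Image(E))<U(K^\times)$. This is impossible, since $\Image(E)$ is in definable bijection with $K$.
\end{proof}

\noindent This leaves two possibilities that our construction does not reach.

\begin{question}
Is there a decidable algebraically closed exponential field with surjective exponential map?
\end{question}

\begin{question}
Is there a superstable exponential field?
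\end{question}

\end{document}
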